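\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\fh{\mathfrak h}
\newcommand\fm{\mathfrak m}
\newcommand\one{\mathbf 1}
\newcommand\CH{\mathrm{CH}}
\newcommand\NL{\mathrm{NL}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\ch{\mathrm{ch}}
\newcommand\td{\mathrm{td}}
\newcommand\tg{\widetilde\gamma}

\title[Tautological cycles of hyper-K\"ahler fourfolds]{Tautological cycles on moduli spaces of hyper-K\"ahler fourfolds}
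\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the tautological conjecture of Bergeron and Li in the Chow ring for hyper-K\"ahler manifolds of $K3^{[2]}$-type: for every polarisation, each $\kappa$-cycle is rationally equivalent to a combination of Noether--Lefschetz cycles. This was known modulo homological equivalence. We show that the multiplication in the Chow motive of the universal family is generated by cycles lying over divisors of the moduli space. The relations needed on the generic fiber come from O'Grady's tenfolds.
\end{abstract}

\maketitle

\section{Notation}

We work over $\CC$, and Chow groups have rational coefficients unless we say otherwise. If $X$ is a hyper-K\"ahler manifold of $K3^{[2]}$-type, with Beauville--Bogomolov form $q$, then $b_2(X)=23$, $H^4(X,\QQ)=\Sym^2H^2(X,\QQ)$, and
$$\int\alpha^4=3q(\alpha)^2,\quad \int c_2\,\alpha^2=30\,q(\alpha),\quad \int c_2^2=828,\quad \int c_4=324$$
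for $\alpha\in H^2(X)$. We write $q^{-1}\in H^2(X)\otimes H^2(X)$ for the inverse form.

As in \cite{Duke,Err}, $\cF_h^\ell$ is a connected component of the moduli stack of $h$-polarised manifolds of this type with full level $\ell$ structure. It has dimension $20$. For large $\ell$ it is a smooth variety, open in an orthogonal Shimura variety. We write $\lambda$ for the class of the line bundle of holomorphic $2$-forms. For a lattice $\Sigma\ni h$, let $\cF_{\Sigma,h}^\ell$ be a component of the moduli stack of $h$-ample $\Sigma$-polarised manifolds, with its universal family and forgetful map
$$\pi:\cU_{\Sigma,h}^\ell\to\cF_{\Sigma,h}^\ell,\qquad \iota_\Sigma:\cF_{\Sigma,h}^\ell\to\cF_h^\ell .$$
Choose $\cL_0,\dots,\cL_r\in\mathrm{Pic}_\QQ(\cU_{\Sigma,h}^\ell)$ lifting a basis of $\Sigma_\QQ$. When $\dim\cF_{\Sigma,h}^\ell\geq3$ the lifts are arbitrary. In smaller dimension we normalise them by $\pi_*(c_1(\cL_i)c_4(T_\pi))=0$, since otherwise this cycle could be any divisor class.

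\begin{definition}
We consider three subalgebras of $\CH^\bullet(\cF_h^\ell)$, with $\Sigma$ varying in each case.
\begin{itemize}
\item $\NL^\bullet(\cF_h^\ell)$ is generated by the images of the maps $\iota_\Sigma$.
\item The \emph{tautological ring} $\mathrm R^\bullet(\cF_h^\ell)$ is generated by the $\kappa$-cycles
$$(\iota_\Sigma\circ\pi)_*\Big(\prod_i c_1(\cL_i)^{a_i}\prod_j c_j(T_\pi)^{b_j}\Big).$$
\item $\mathrm{DR}^\bullet(\cF_h^\ell)$ is generated by the $\kappa$-cycles with all $b_j=0$.
\end{itemize}
\end{definition}

The Chow motive of $X$ is $\fh(X)$. Composition of correspondences is written $\circ$, with the target on the first factor, and a cycle on $X$ appearing in a composition acts by multiplication.

\section{Products in a family: the obstacle}

Marian, Oprea and Pandharipande \cite{MOP} conjectured that $\mathrm R^\bullet=\NL^\bullet$ for $K3$ surfaces, and Pandharipande and Yin \cite{PY} proved this using Gromov--Witten theory. Bergeron and Li \cite{Duke} extended the conjecture to all hyper-K\"ahler manifolds. For $K3^{[2]}$-type they proved that the two rings have the same image in cohomology \cite{Duke,Err}.

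The difficulty is the one isolated in \cite[\S2]{Err}. The cohomology of a smooth projective family splits according to the degree along the fibers, but products do not respect the splitting \cite{Vo12}, and the $\kappa$-cycles are made of the error terms. Bergeron and Li control these terms with the theorem of \cite{BLMM} that Hodge classes on the base are Noether--Lefschetz in a large range of degrees. In the Chow ring the corresponding statement is available for divisors:
\begin{quote}
$(\dagger)$\quad If $\dim\cF_{\Sigma,h}^\ell\geq3$, then $\CH^1(\cF_{\Sigma,h}^\ell)$ is spanned by Noether--Lefschetz divisors \cite{BLMM}.
\end{quote}
We will see that this is enough. All the error terms are polynomials in those of codimension one on the base, and these can be represented by cycles lying over divisors.

\section{The tautological conjecture in the Chow ring}

Our main result is the following.

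\begin{theorem}\label{main}
For hyper-K\"ahler manifolds of $K3^{[2]}$-type, every polarisation type $h$ and every level $\ell$, we have
$$\mathrm{DR}^\bullet(\cF_h^\ell)=\mathrm R^\bullet(\cF_h^\ell)=\NL^\bullet(\cF_h^\ell)\quad\text{in }\CH^\bullet(\cF_h^\ell).$$
\end{theorem}

We deduce it from a description of the generic fiber.

\begin{theorem}\label{fiber}
Let $X$ be a very general member of $\cF_h^\ell$. There is a symmetric cycle $L\in\CH^2(X\times X)$ of class $q^{-1}$ with the following properties, where $l=\Delta^*L$.
\begin{enumerate}
\item[(i)] $c_2(X)=\frac65\,l$ and $L\circ l\circ L=25L$. Thus $\frac1{25}L\circ l$ cuts out a summand $V$ of $\fh(X)(1)$, carrying a symmetric form $q$ with inverse $L$.
\item[(ii)] Let $F_k:\Sym^kV\to\one(k-4)$ be the map $v\mapsto\int v^k$. Then $F_4(v)=3q(v)^2$, and $F_k=0$ for $k\leq5$, $k\neq4$.
\item[(iii)] Put $(A^0,\dots,A^4)=(\one,V,\Sym^2V,V,\one)$. The maps $(e_0,\dots,e_4)=(1,v,v^2,lv,l^2)$ define an isomorphism $\bigoplus_iA^i(-i)\to\fh(X)$.
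\end{enumerate}
If $\ell$ is sufficiently divisible, $L$ is defined on the generic fiber over $\cF_h^\ell$.
\end{theorem}

Relations of this kind were found by Shen and Vial \cite{SV}. They are known for Hilbert squares and for Fano varieties of lines on cubic fourfolds \cite{SV,FLV}. The idea of defining $L$ by Markman's sheaf \cite{Mar20} is also from \cite{SV}. To treat all polarisations we realise $X$ as the deepest stratum of a singular O'Grady tenfold, whose resolution has Picard number two. There we use Rie\ss's lifts of monodromy operators \cite{R14,R16}, or coisotropic subvarieties of the kind studied by Voisin \cite{Vo16}.

\section{Proof of Theorem \ref{main}}\label{S4}

In this section we assume Theorem \ref{fiber}. We take $\ell$ sufficiently divisible and write $\pi:\cU\to B$ for the universal family over $B=\cF_h^\ell$.

\subsection{Noether--Lefschetz loci and vertical cycles}

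Call $W\to B$ \emph{special} if $W$ is a connected finite \'etale cover of some $\cF_{\Sigma,h}^\ell$. Such a map is finite and unramified, and locally it is a linear section of the period domain. Its normal bundle is a sum of line bundles of class $-\lambda$. The components of a fiber product of special varieties are special.

Let $N(W)\subset\CH^\bullet(W)$ be the span of the pushforwards of powers of $\lambda$ from special varieties over $W$. By the excess intersection formula, the $N(W)$ are rings, stable under pullback and pushforward between special varieties. By $(\dagger)$, $N(B)=\NL^\bullet(B)$ and this ring contains $\CH^1(B)$.

A cycle on a fiber power of $\cU$ is \emph{vertical} if it vanishes on the generic fiber. It is then a sum of cycles $j_*z$, where $j:Z\to B$ is proper and generically finite onto a prime divisor, $Z$ is smooth and connected, and $z$ is a cycle on the family over $Z$. If the divisor is Noether--Lefschetz we take $Z$ special. For any smooth variety $W$ mapping to $B$,
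\begin{equation}\label{bc}
(j_*z)|_W=\sum_a n_a\,(j_a)_*(z|_{W_a}).
\end{equation}
Here the $W_a$ are smooth of dimension $\dim W-1$ and proper over $W\times_BZ$, the cycle $\sum n_a[W_a]$ represents the refined intersection of $W$ and $Z$, and $j_a:W_a\to W$ is the projection.

Iterating \eqref{bc} shows that any product over $B$ of $21$ vertical cycles is zero. Restriction of relative correspondences to the generic fiber is therefore surjective with nilpotent kernel. In particular idempotents lift, and generic isomorphisms are isomorphisms.

We may thus extend $V$ to a summand of the relative motive $\fh(\cU/B)(1)$, and $L$ to a symmetric nondegenerate element of $V\otimes V$. We define $q$, $l$, $F_k$ and $e_i$ over $B$ by the same formulas, and get
\begin{equation}\label{dec}
\bigoplus_iA^i(-i)\cong\fh(\cU/B).
\end{equation}

A \emph{tensor of degree $s$} over $W$ is a morphism $\one\to V^{\otimes r}(s)$ of motives over $W$. Using $q$, we contract tensors and identify them with morphisms between tensor powers of $V$. For $r=0$ a tensor is an element of $\CH^s(W)$. A tensor of degree $0$ has a Betti realisation, which is a flat family of Hodge classes.

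\begin{definition}
Let $W$ be special. A tensor over $W$ is \emph{good} if it is obtained by linear combinations, tensor products and contractions from tensors of degree $\leq0$ over $W$, pullbacks of vertical tensors of degree $1$ over $B$, and divisor classes in $N(W)$. A cycle on $\cU_W$ is \emph{good} if its components in \eqref{dec} are good.
\end{definition}

\begin{proposition}\label{goodNL}
Every good element of $\CH^\bullet(W)$ lies in $N(W)$.
\end{proposition}

\begin{proof}
It suffices to treat a full contraction $\theta$ of
$$\phi\otimes(j_{1*}z_1)|_W\otimes\dots\otimes(j_{k*}z_k)|_W,$$
where $\deg\phi\leq0$ and $z_i$ has degree $0$ over $Z_i$. By \eqref{bc}, $\theta$ is a sum of pushforwards from smooth varieties $W_a$ representing the refined intersection $W\cdot Z_1\cdots Z_k$. The class pushed forward is the contraction of $\phi\otimes z_1\otimes\dots\otimes z_k$, in $\CH^{\deg\phi}(W_a)$. It vanishes if $\deg\phi<0$. Otherwise it is a number, computed by the Betti realisations at any point of $W_a$.

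Suppose $Z_i$ is not special. At a very general point the fiber has Picard number one, and its transcendental Hodge structure $h^\perp$ has only scalar endomorphisms. Indeed a non-scalar endomorphism confines the period to an eigenspace of dimension at most $11$, whereas $\dim Z_i=19$. By Zarhin's theorem \cite{Zar} the Hodge group is $\mathrm{SO}(h^\perp)$. The realisation of $z_i$ is fixed by this group, so it is the restriction of a flat section over all of $B$.

Number the $Z_i$ so that exactly $Z_1,\dots,Z_m$ are special. The number attached to $W_a$ then depends only on the connected component of $W\times_BZ_1\times_B\dots\times_BZ_m$ to which $W_a$ maps. The contribution of each component to $W\cdot Z_1\cdots Z_m$ lies in $N(W)$. Hence $\theta$ is an element of $N(W)$ multiplied by the divisor classes $j_{i*}[Z_i]$, $i>m$, and these lie in $N(B)$.
\end{proof}

\subsection{Inductive step}

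\begin{proposition}\label{Fgood}
All the tensors $F_k$ are good over $B$.
\end{proposition}

\begin{proof}
Consider the morphism
$$\rho:\Sym^3V\to\fh(\cU/B)(3),\qquad \rho(v)=v^3-\tfrac3{25}\,q(v)\,l\,v .$$
It is the projection onto traceless tensors followed by multiplication. Write $\rho=\sum e_i\circ\rho_i$, with $\rho_i$ of degree $3-i$. The pairing $G_{ij}=\int e_ie_j$ is a contraction of $F_{i+j}$. For $i+j=4$ it is generically perfect by (ii), hence perfect. We have two identities:
\begin{align}
\int\rho(v)\,e_j&=\sum_iG_{ij}(\rho_iv,\cdot\,),\label{lin}\\
\int\rho(u)\rho(v)w^{k-6}&=\sum_{i,j}\int e_i(\rho_iu)\,e_j(\rho_jv)\,w^{k-6}\qquad(k\geq6).\label{quad}
\end{align}
The left side of \eqref{lin} is a contraction of $F_{j+3}$.

We claim that $F_k$ can be recovered from the left side of \eqref{quad} by a linear formula involving only $q$ and permutations. First consider an ordinary quadratic space of dimension $23$. The map sending a symmetric $6$-linear form $F$ to the function $F(u,u,u,v,v,v)$ of isotropic vectors $u,v$ is injective. Indeed the source has multiplicity one as a representation of the orthogonal group, with summands generated by the forms $q^i\cdot(x,\cdot)^{6-2i}$ for $x$ isotropic, and none of these is killed. So the map has an equivariant left inverse. This is an identity in the Brauer algebra on six strands with parameter $23$, which acts faithfully since $6\leq23$. The identity therefore holds for $V$, proving the claim.

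On the generic fiber $G_{ij}=0$ for $i+j<4$. There \eqref{lin} with $j=0,1,2$ and (ii) give $\rho_4=\rho_3=\rho_2=0$. Then \eqref{quad} gives $F_6=F_7=0$, and \eqref{lin} with $j=3,4$ gives $\rho_1=\rho_0=0$. By \eqref{quad} again, $F_k=0$ for all $k\geq6$. So over $B$ the tensors $\rho_i$ and $F_k$, $k\neq4$, are vertical. Call them \emph{basic}.

Every basic tensor of degree $\geq2$ is a sum of contractions of products of tensors of degree $0$ with at least two basic tensors. For $F_k$, $k\geq6$, this follows from \eqref{quad}. For $\rho_1$ and $\rho_0$ it follows from \eqref{lin} with $j=3,4$, by inverting $G_{13}$ and $G_{04}$ and using the statement for $F_6$ and $F_7$.

Now substitute these expressions repeatedly in $F_k$. Each substitution increases the number of basic factors, and a term with $21$ of them vanishes. So the process stops, and it leaves only factors of degree $\leq0$ and vertical factors of degree $1$.
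\end{proof}

\subsection{End of the proof}

The matrix $(G_{ij})$ is an invertible matrix of degree $0$ plus a good vertical one. Its inverse is a finite geometric series, so it is good. It follows that products of good cycles are good, and so are their images under $\pi_*$. The relative diagonal is the inverse of the pairing $(G_{ij})$, so $c_4=c_4(T_\pi)=\Delta^*\Delta$ is good.

By (i), the components of $c_2=c_2(T_\pi)$ of positive degree are vertical. Hence $c_2=\pi^*x+c'$, with $c'$ good and $x\in\CH^2(B)$. The symplectic form shows that $c_1$ and $c_3$ are polynomials in $\lambda$ and $c_2$ divisible by $\lambda$. Since $\ch(R\pi_*\cO)=1+e^{-\lambda}+e^{-2\lambda}$, Grothendieck--Riemann--Roch gives
$$\pi_*(10c_2^3-9c_2c_4)\in\lambda\cdot\CH^1(B).$$
The right side consists of good elements. The left side equals
$$(30\cdot828-9\cdot324)\,x+\pi_*(10c'^3-9c'c_4).$$
So $x$ is good, and so are all the Chern classes.

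Let $W=\cF_{\Sigma,h}^\ell$. The only component of $c_1(\cL_i)$ of positive degree is a class $y\in\CH^1(W)$. If $\dim W\geq3$, then $y\in N(W)$ by $(\dagger)$. Otherwise our normalisation gives $324\,y=-\pi_*((c_1(\cL_i)-\pi^*y)c_4)$, which is good. In both cases $c_1(\cL_i)$ is good.

By Proposition \ref{goodNL}, every $\kappa$-cycle is therefore a combination of pushforwards of powers of $\lambda$ from special varieties. This statement descends to any level by pushing forward along the finite \'etale covers. So $\mathrm R^\bullet\subset\NL^\bullet$ for all $\ell$. Finally $\NL^\bullet\subset\mathrm{DR}^\bullet\subset\mathrm R^\bullet$, because the fourth power of a relatively ample class pushes forward to a nonzero multiple of $[W]$. \qed

\section{Proof of Theorem \ref{fiber}}

Here $X$ has Picard number one. The cycle $L$ will be rational, so we may check identities with real coefficients, and we rescale $h$ so that $q(h)=1$. We put $b=\frac1{12}c_2(X)$. Subscripts $1,2$ on cycles of $X$ denote pullbacks to $X\times X$, and $H=h_1+h_2$. We omit Tate twists.

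\subsection{Singular moduli spaces}

Write $h=h_S+t\delta$ in the lattice $H^2(S^{[2]})=H^2(S)\oplus\langle\delta\rangle$, and choose the $K3$ surface $S$ so that $h_S$ is algebraic. It is projective since $h_S^2>0$. We may take $X$ to be a very general small deformation of $X_0=S^{[2]}$ on which $h$ remains algebraic \cite[\S7]{Mar11}.

Let $Y_0$ and $Y'_0$ be the moduli spaces of semistable sheaves on $S$ with Mukai vectors $2v$ and $3v$, where $v=(1,0,-1)$, for a generic polarisation. Direct sum identifies $\Sym^2X_0$ and $Y_0\times X_0$ with the normalisations of their singular loci. We have $H^2(Y'_0)\cong v^\perp$ \cite{PR}, and locally trivial deformations of $Y'_0$ are unobstructed and satisfy the local Torelli theorem \cite{BL}.

A locally trivial deformation deforms the normalised strata and their covers that are \'etale in codimension one. By the K\"unneth formula, $Y_0\times X_0$ and the powers of $X_0$ deform as products. For each factor $X_0$ that occurs, $H^2(Y'_0,\QQ)\to H^2(X_0,\QQ)$ is a multiple of the Mukai identification. By local Torelli all these factors deform in the same way, and every small deformation of $X_0$ occurs. We obtain projective varieties $Y,Y'$ \cite{BL} and finite maps
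$$X\times X\to Y,\qquad Y\times X\to Y',$$
where the first map and the composite $X^3\to Y'$ are symmetric.

The blow-up $M$ of $Y$ along its reduced singular locus is a hyper-K\"ahler manifold of OG10 type \cite{OG,LS}. Its N\'eron--Severi space has an orthogonal basis consisting of the exceptional divisor $\Xi$ and a class, again written $h$, that comes from $Y$ and pulls back to $H$ on $X\times X$. Over $X\times X\setminus\Delta$, the divisor $\Xi$ gives a smooth conic bundle $\PP$. The part of $\Xi$ over the diagonal has dimension $7$.

\subsection{The sheaf of rank two}

Write $\equiv$ for equality of correspondences modulo those of the form $R\circ[X\times X]$ or $[X\times X]\circ R$.

\begin{lemma}\label{sheaf}
Let $\Lambda\in\CH^2(X\times X)$ be the characteristic class $c_2-c_1^2/4$ of $\PP$. It is symmetric, its cohomology class is $q^{-1}+b_1+b_2$, and $\Delta^*\Lambda=c_2(X)$. There are a number $a$ and correspondences $R,R'$ such that $K=\frac1{12}\Lambda^2+a\Delta$ satisfies
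\begin{align}
K\circ\Lambda+\Lambda\circ K&\equiv\Lambda\circ b\circ\Lambda,\label{C2}\\
\Delta-K\circ K&\equiv\Lambda\circ R+R'\circ\Lambda.\label{C4}
\end{align}
\end{lemma}

\begin{proof}
Symmetry is clear. On $X_0\times X_0$ we have $\PP=\PP(\cE_0)$, where $\cE_0$ is the relative $\mathcal Ext^1$ of the two universal ideal sheaves \cite{OG}. This sheaf is reflexive of rank two. Modulo torsion, its pullback to the blow-up of the diagonal is locally free, and is a twist of the null-correlation bundle on each exceptional fiber $\PP^3$ \cite{Mar20}. It is the kernel of an autoequivalence of $D^b(X_0)$ \cite{Add}.

Riemann--Roch gives $c_1(\cE_0)=\delta_1-\delta_2$ and $\ch_2(\cE_0)=\frac12(\delta_1^2+\delta_2^2)-I$, where $I$ is the incidence correspondence. Let $s$ be the class of the subschemes meeting a given point. Then
$$[I]=q^{-1}+2s_1+2s_2+\tfrac12\delta_1\delta_2,\qquad c_2(X_0)=24s-3\delta^2$$
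(see \cite{SV}), which gives the class of $\Lambda$.

Locally on $X_0\times X_0$, including near the diagonal, the deformation of $\PP$ is trivial. So $\cE_0$ deforms, locally trivially, to a twisted reflexive sheaf $\cE$ on $X\times X$. Its twist is a product of twists on the factors, by the K\"unneth formula for $H^2(X\times X,\mu_2)$.

In particular $\PP$ extends over the exceptional divisor $\PP(T_X)$ as a family of projectivised null-correlation bundles. Each of these determines a symplectic form up to a scalar. The forms span a line bundle of $2$-forms whose square is $K_X$, so this line bundle is trivial. The extension is therefore $\PP(\cO(-1)^\perp/\cO(-1))$, of characteristic class $c_2(X)+\zeta^2$, where $\zeta=c_1(\cO(1))$. The pullback of $\Delta^*\Lambda$ to $\PP(T_X)$ differs from this by $\zeta$ times a divisor class. The projective bundle formula gives $\Delta^*\Lambda=c_2(X)$.

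The trace map from the convolution of $\cE$ with its adjoint to $\cO_\Delta$ is an isomorphism on the central fiber, hence on $X\times X$. Put $\kappa=\ch(\cE)e^{-c_1(\cE)/2}$, and let $\kappa^\vee$ be the corresponding class of the derived dual. Grothendieck--Riemann--Roch gives
$$\kappa^\vee\circ\td_X\circ\kappa=\td_X^{-1}.$$
Away from the diagonal $\cE$ is locally free of rank two. So both $\kappa$ and $\kappa^\vee$ are symmetric and begin with $2-\Lambda+K$. The components of codimension $2$ and $4$ of the last equation are \eqref{C2} and \eqref{C4}.
\end{proof}

Let $\varpi$ be the idempotent correspondence
$$\varpi(x)=x-\tfrac13\Big(\int h^4x\Big)[X]-\tfrac13\Big(\int h^3x\Big)h .$$
Put $\gamma=(\varpi\otimes\varpi)\Lambda$ and $m=\frac13\Lambda_*h^4$, so that $m$ is homologous to $b$. We define $L$ by
\begin{equation}\label{Ldec}
L=\gamma+h_1h_2,\qquad\text{so that}\quad\Lambda=\gamma+h_1h_2+m_1+m_2 .
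\end{equation}

The pair $(X,L)$ is canonically attached to $(M,h,\Xi)$. It is thus defined over the function field of a fine moduli space of such triples with level structure. By the global Torelli theorem \cite{Mar11}, that space is birational to a congruence quotient of the period domain of $h^\perp\subset H^2(X)$. For sufficiently divisible $\ell$, $\cF_h^\ell$ dominates it and $X$ pulls back to the generic fiber. This proves the last assertion of Theorem \ref{fiber}.

\subsection{Extending $\gamma$ to the tenfold}

For a smooth projective variety $W$, call $\theta\in\CH^2(W\times X)$ \emph{reduced} if $(1\otimes\varpi)\theta=\theta$. The argument of Bloch and Srinivas \cite{BS} gives:
\begin{quote}
$(\ddagger)$\quad A reduced cycle $\theta$ is determined by its restrictions $\theta_w\in\CH^2(X)$ for general $w\in W$.
\end{quote}
Indeed, if these vanish, then $\theta$ is supported over a divisor of $W$. Since $H^1(X)=0$, it is then of the form $\alpha\times[X]+\beta\times h$, and $1\otimes\varpi$ kills it.

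\begin{lemma}\label{extend}
There is a reduced cycle $\tg\in\CH^2(M\times X)$ such that $\tg_\xi=\gamma_{x}+\gamma_{y}$ whenever $\xi\in\Xi$ lies over $(x,y)$.
\end{lemma}

\begin{proof}
Let $\cN$ be the pullback of $\Omega^1_{Y'}$ to $M\times X$, modulo torsion. We will show that for general $\xi\in\Xi$,
\begin{equation}\label{chN}
\ch_2(\cN)_\xi=c\,(\Lambda_x+\Lambda_y)+c',
\end{equation}
with $c\neq0$ and $c'\in\CH^2(X)$ independent of $\xi$. We then obtain $\tg$ by rescaling, subtracting a pullback from $X$ and applying $1\otimes\varpi$. The formula for all $\xi$ follows by specialisation.

Let $U\subset X^3$ be the set of triples of distinct points. Near the image of a point of $U$, the variety $Y'$ is analytically $\CC^{12}\times\operatorname{Spec}\mathsf R$, where $\operatorname{Spec}\mathsf R$ is the Hamiltonian reduction of $\bigoplus_{i\neq j}W_{ij}$ by $(\CC^*)^3$; here $1\leq i,j\leq3$, $\dim W_{ij}=2$ and $W_{ji}=W_{ij}^*$ \cite{AS,BZ}. The graded domain $\mathsf R$ is generated by products of coordinates along cycles of length two and three. These span $\mathsf R_2$, of dimension $10$, and $\mathsf R_3=\mathsf R_3^+\oplus\mathsf R_3^-$, where the sign is the orientation of the cycle. The singular locus has three branches, which are cones over the conics $\PP(W_{ij})$. Restriction to them maps $\mathsf R_2$ onto $\bigoplus_{i<j}\mathfrak{sl}(W_{ij})$. Over $U$ the three conics form the pullbacks $\PP_{ij}$ of $\PP$.

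Locally $M\times X$ is the resolution of the branch $\{1,2\}$, and $\PP_{12}$ is its exceptional divisor. The sheaf $\cN$ is locally free in codimension one, hence along all of $\PP_{12}$ by homogeneity of the model. Its restriction to $\PP_{12}$ is an extension of $\Omega_U^1$ by a quotient $Q$ of the conormal bundle of the stratum. That conormal bundle has fiber $\fm/\fm^2=\mathsf R_2\oplus\mathsf R_3$, where $\fm=\mathsf R_{>0}$.

We determine the structure group of $Q$. Since $\mathsf R$ is a domain, two nonzero elements of $\fm/\fm^2$ have product zero in $\fm^2/\fm^3$ exactly when one lies in $\mathsf R_3^+$ and the other in $\mathsf R_3^-$. So $\mathsf R_3$ is intrinsic, and hence so is the filtration of $\mathsf R$ by degree. Let $G\subset\mathrm{GL}(\fm/\fm^2)$ be the algebraic group of those maps which
\begin{itemize}
\item preserve $\mathsf R_3$, and whose graded part extends to an automorphism of $\mathsf R$ preserving each branch;
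\item preserve the family of quotients $Q_\xi$, $\xi\in\PP(W_{12})$.
\end{itemize}
Local triviality gives a $G$-torsor on $U$. It reduces to $G^0$ since $U$ is simply connected.

The map $G^0\to\prod_{i<j}\mathrm{PGL}(W_{ij})$ is surjective, and its kernel is solvable. Indeed the kernel acts by scalars on each $\mathfrak{sl}(W_{ij})$, so it acts on $\mathsf R_2$ through a solvable group. The ratio of two monomials in $\mathsf R_3^\pm$ is a rational function in elements of $\mathsf R_2$. So a graded automorphism that fixes $\mathsf R_2$ and preserves $\mathsf R_3^\pm$ acts on $\mathsf R_3^\pm$ by a scalar.

Up to isogeny, the stabiliser of $\xi$ therefore has reductive quotient $\mathrm{SL}(W_{13})\times\mathrm{SL}(W_{23})$ times a torus. It follows that $\ch_2(Q)$ is a linear combination of $\Lambda_{13}$, $\Lambda_{23}$ and products of divisors. The first two coefficients are proportional to the Dynkin indices of the representations of these two groups on $Q_\xi$, and they agree by symmetry.

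It remains to see that they are nonzero. The group $\mathrm{SL}(W_{13})$ acts nontrivially on the irreducible model and fixes the branch $\{1,2\}$ pointwise. Being reductive, it acts nontrivially on the cotangent space at a general point of that branch. Hence it acts nontrivially on the fibers of the vector bundle $\cN$, and so on $Q_\xi$. This proves \eqref{chN} away from $x$ and $y$, and removing two points does not change $\CH^2(X)$.
\end{proof}

We regard $\gamma$ and $\tg$ as cycles on $X$ and $M$ with a parameter in $X$. For a cycle $\theta$ on $M$, we write $\int_M\theta\,\tg^k\in\CH^\bullet(X^k)$ for the pushforward of the product of $\theta$ with $k$ copies of $\tg$ having independent parameters. We define $\langle\theta\gamma^k\rangle=\int_X\theta\gamma^k$ in the same way. On $X\times X$ we put $\Gamma_{(x,y)}=\gamma_x+\gamma_y$ and $\{\theta\,\Gamma^k\}=\int_{X\times X}\theta\,\Gamma^k$.

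\subsection{An invariance property}

\begin{proposition}\label{inv}
Let $D,D'$ be an isotropic basis of $\mathrm{NS}(M)_\RR$, and let $i\neq j$. Then $\int_M\theta\,D^iD'^j\tg^k=0$ if $\theta=1$, and also if $\theta=c_2(M)$ and $i+j$ is even.
\end{proposition}

\begin{proof}
We use the following result of Rie\ss\ \cite{R14,R16}, based on \cite{Huy,Mar11}. A parallel transport Hodge isometry $g$ between projective hyper-K\"ahler manifolds is a product of birational maps and reflections in prime exceptional divisors, and each of these is induced by a specialisation of graphs of isomorphisms. So $g$ is induced by a correspondence $Z_g$ which respects products, integration and Chern classes, also in the presence of parameters. Each such specialisation is the graph of a birational map plus components that dominate neither factor.

\emph{Case 1: $\mathrm{NS}(M)_\QQ$ is anisotropic.} Let $\sigma$ be the reflection in $\Xi$. The birational map occurring in $Z_\sigma$ is symplectic and preserves the movable cone, which has $h$ on its boundary. So it acts on $H^2$ trivially or as a reflection. The second case is impossible: an integral reflection in a negative vector of the OG10 lattice is defined by a class of square $-2$, or of square $-6$ and divisibility $3$, and the orthogonal of such a class misses the interior of the movable cone \cite{MO}. Hence the birational map is the identity \cite{MW}, and $Z_\sigma$ acts trivially on $\CH_0(M)$.

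Pell's equation gives a monodromy operator $g$ which is trivial on the transcendental lattice and has infinite order on $\mathrm{NS}(M)$. The correspondence $Z_\sigma\circ Z_g\circ Z_\sigma\circ Z_g^{-1}$ acts trivially on $\CH_0(M)$, so it fixes $\tg$ by $(\ddagger)$. It multiplies $D$ by some $\epsilon>0$, $\epsilon\neq1$, and $D'$ by $\epsilon^{-1}$. The integral equals $\epsilon^{i-j}$ times itself, so it vanishes.

\emph{Case 2: $\mathrm{NS}(M)_\QQ$ is isotropic.} We may assume that $i>j$ and that $D$ is primitive and in the closure of the positive cone. The monodromy group is $\mathrm O^+(H^2(M,\mathbb Z))$ \cite{On}, and by Eichler's criterion it acts transitively on such vectors.

Let $J\to\PP^5$ be the intermediate Jacobian fibration of a general cubic fourfold \cite{LSV}. For its isotropic class, the Hodge structure $D^\perp/D$ is the primitive cohomology of the cubic \cite{DMS}. Since $X$ is very general, we can choose the cubic so that this Hodge structure agrees with the one coming from $M$. The period of $M$ then lies on the degenerate twistor line of $J$. The manifolds on that line are K\"ahler and fibered over $\PP^5$ with the same fibers as $J$ \cite{Ver,SoV}. Applying some $Z_g$, we may assume that $M$ is one of them and that $D$ is the pullback of the hyperplane class. In particular $D^6=0$, and we may assume $1\leq i\leq5$.

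There is an irreducible subvariety of $\PP^5$ of codimension $i$ whose general point is a hyperplane section with $i$ nodes in general position. Indeed, take a smooth cubic fourfold containing a cubic threefold with five such nodes. Moving the hyperplane smooths the nodes independently, so these strata exist and persist when the fourfold moves. The fiber over such a point is integral and contains a dense semi-abelian variety of toric rank $i$ \cite{LSV}. Thus a multiple of $D^i$ is an irreducible variety covered by rational varieties of dimension $i$.

Let $W\to Z$ be a smooth projective model of its maximal rationally connected fibration. The symplectic form $\omega$ has generic rank at least $10-2i$ on $W$, and it descends to $Z$. So the fibers have dimension exactly $i$, and $\int_Z(\omega\bar\omega)^{5-i}\neq0$. By $(\ddagger)$, $\tg|_W$ is pulled back from $Z$. It now suffices to show that $\theta D'^j|_W$ pushes forward to zero on $Z$. This is clear if its codimension is less than $i$. Otherwise $\theta=c_2$ and $j=i-2$, and the pushforward is a multiple of $[Z]$. The multiple is zero because $\int_Mc_2D^iD'^{i-2}(\omega\bar\omega)^{5-i}=0$ by the Fujiki relation for $c_2$.
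\end{proof}

Put $P=\langle h^2\gamma^2\rangle=\gamma\circ h^2\circ\gamma$.

\begin{lemma}\label{rel}
For odd $j$ we have $\{H^j\Gamma^k\}=\{\Lambda H^j\Gamma^k\}=0$. For even $j$,
\begin{equation}\label{E1}
\{\Lambda H^j\Gamma^k\}=\frac{9}{2(j+1)}\{H^{j+2}\Gamma^k\}.
\end{equation}
Moreover
\begin{equation}\label{E2}
\{b_1(\Lambda H^2-\tfrac32H^4)\Gamma^2\}\in\RR P .
\end{equation}
\end{lemma}

\begin{proof}
By $(\ddagger)$, $\tg$ and $\Gamma$ agree on a smooth compactification of $\PP$ mapping to $M$ and to $X\times X$. The map $\PP\to\Xi$ has degree two. The class $\Xi|_\PP$ is the relative canonical class; it has degree $-2$ on the fibers and square $-4\Lambda$. Hence
$$\int_M\Xi^2h^j\tg^k=-\{H^j\Gamma^k\},\qquad \int_M\Xi^4h^j\tg^k=4\{\Lambda H^j\Gamma^k\}.$$
By Proposition \ref{inv}, the polynomial $\alpha\mapsto\int_M\alpha^d\tg^k$ on $\mathrm{NS}(M)_\RR$ vanishes for odd $d$ and is proportional to $q(\alpha)^{d/2}$ for even $d$. This proves the first assertion. For even $j$ it gives
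$$(j+1)\,q(h)\int_M\Xi^4h^j\tg^k=3\,q(\Xi)\int_M\Xi^2h^{j+2}\tg^k,$$
where $q$ is the form of $M$. This is \eqref{E1} up to a constant independent of $j$ and $k$. The constant is fixed by $\{\Lambda H^6\}=405$ and $\{H^8\}=630$.

The last displayed identity also holds with $c_2(M)$ inserted. On $\PP$, the bundle $T_M$ is filtered with quotients $\cO(-\Xi)$, $T_{X\times X}$ and $\cO(\Xi)$. So $\Xi\cdot c_2(M)$ is the sum of the pushforward of $6(b_1+b_2)$, of $-\Xi^3$, and of a $7$-dimensional cycle over the diagonal. Take $j=k=2$. The second term contributes a multiple of $\{H^6\Gamma^2\}=90P$, by Proposition \ref{inv}. The third contributes a multiple of $P$, since $h$ and $\tg$ restrict there to $2h$ and $2\gamma$. The first gives \eqref{E2}.
\end{proof}

\subsection{Solving the relations}

To expand $\{\theta\,\Gamma^k\}$ we substitute \eqref{Ldec} and distribute the $k$ factors between the two copies of $X$. Most terms vanish. By the definition of $\gamma$ we have $\langle h^j\gamma\rangle=0$ for all $j$. Also
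$$\langle\theta\gamma^k\rangle=0\qquad\text{if }k\leq2\text{ and }\operatorname{codim}\theta+k<4,$$
since this cycle has codimension at most one and is homologically trivial. Recall that $\int h^4=3$ and $\int mh^2=\int bh^2=\frac52$. We put
$$p=\gamma\circ h^2,\quad P_m=\gamma\circ m\circ\gamma,\quad P_b=\gamma\circ b\circ\gamma,\quad\tau=\langle\gamma^3\rangle,$$
and let $\Theta=\frac12\gamma\cdot\gamma\in\CH^4(X\times X)$. In cohomology $p\circ\gamma=\gamma$, $P_m=P_b=\frac52\gamma$ and $\tau=0$.

\subsubsection*{Step 1: parity}
Let $f=\int_Xe^{th+\gamma}$ and $f_m=\int_Xm\,e^{th+\gamma}$. These are polynomials in $t$ over the commutative ring $\prod_k\CH^\bullet(X^k)^{\mathfrak S_k}$, whose product is the symmetrised exterior product. By Lemma \ref{rel}, $f^2$ is even in $t$. The term of $f$ with $k=0$ is $t^4/8$, so the even part of $f$ is not a zero divisor, and $f$ is even. The odd part of $\{\Lambda e^{tH+\Gamma}\}$ is then that of $2ff_m$, so $f_m$ is even too. Thus
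$$\langle h^j\gamma^k\rangle=\langle mh^j\gamma^k\rangle=0\qquad\text{for odd }j .$$

\subsubsection*{Step 2: four identities}
For $(j,k)=(4,2)$, equation \eqref{E1} reads
$$12\,p\circ P+24P+(30P+6P_m)=81P.$$
The three terms on the left come from $\gamma$, $h_1h_2$ and $m_1+m_2$. For $(j,k)=(2,3)$ it reads $2(p_1+p_2+p_3)\tau+5\tau=9\tau$, where $p_i$ is $p$ acting on the $i$-th factor. Hence
\begin{align}
P_m&=(\tfrac92p-2p^2)\circ\gamma,\label{Pm}\\
(p_1+p_2+p_3)\tau&=2\tau.\label{tau}
\end{align}
Let $\tau'$ be the contraction of one factor of $\tau$ with $bh^2$. Expanding \eqref{E2} gives
\begin{equation}\label{Pb}
p\circ P_b+P_b\circ p^t+\tau'+\tfrac52P_m-2P_b=\tfrac{25}4P,
\end{equation}
where the last coefficient is read off in cohomology. Finally we apply $\varpi\otimes\varpi$ to \eqref{C2} and get
\begin{equation}\label{RR}
\varpi\circ\Theta\circ\gamma+\gamma\circ\Theta\circ\varpi^t+2P_m+12a\,\gamma=6P_b .
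\end{equation}
In cohomology this gives $a=\frac56$.

\subsubsection*{Step 3: the eigenvalues of $p$}
By parity, both $\Lambda$ and $[X\times X]$ kill $h\circ\gamma$, and
$$K\circ h\circ\gamma=\tfrac16\,h\circ(p+5)\circ\gamma+h\times z$$
for some cycle $z$. Also $K_*h\in\RR h$. Composing \eqref{C4} with $h\circ\gamma$ therefore gives
$$h\circ(p-1)(p+11)\circ\gamma=\gamma\circ R''+h\times z_1+m\times z_2+[X]\times z_3 .$$
Integrating the first factor against $h^3$ shows that $z_1=0$. Integrating it against $h\gamma^{k-1}$ then shows that
\begin{equation}\label{spec}
(p_i-1)(p_i+11)\langle h^2\gamma^k\rangle=0\qquad(1\leq i\leq k).
\end{equation}
For $k=2$ this says $p(p-1)(p+11)\circ\gamma=0$. So $\gamma$ is the sum of three eigencomponents $\gamma_{[\epsilon]}=\pi_\epsilon\circ\gamma$, where $\epsilon\in\{1,0,-11\}$ and $\pi_\epsilon$ is a polynomial in $p$. They are symmetric, since $p\circ\gamma=\gamma\circ p^t$. By \eqref{tau}, the only possible components of $\tau$ have type $(1,1,0)$, up to order.

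\subsubsection*{Step 4: only the eigenvalue $1$ occurs}
Let $\epsilon\in\{0,-11\}$. Applying $\pi_\epsilon\otimes\pi_\epsilon$ to \eqref{Pb} kills $\tau'$. With \eqref{Pm} we get $(\pi_\epsilon\otimes\pi_\epsilon)P_b=\frac52\epsilon\,\gamma_{[\epsilon]}$. Then \eqref{RR} becomes
\begin{equation}\label{eps}
\pi_\epsilon\circ\varpi\circ\Theta\circ\gamma_{[\epsilon]}+(\text{its transpose})+(10-6\epsilon-4\epsilon^2)\gamma_{[\epsilon]}=0 .
\end{equation}
The cycle $2\Theta\circ\gamma$ is the restriction of $\tau$ to a partial diagonal. So $\Theta\circ\gamma_{[-11]}=0$, and $\gamma_{[-11]}=0$.

Let $T$ be the image of the idempotent $\gamma_{[1]}\circ h^2$. It has dimension $22$ and carries the form $q(x,y)=\int h^2xy$, with inverse $\gamma_{[1]}$. Let $F$ be the restriction of $\langle\gamma^4\rangle$ to $T$, and let $q_2$ be the sum of the three products $q(x,y)q(z,w)$. On $T$, equation \eqref{E1} for $(j,k)=(2,4)$ reads
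$$8F+4q_2+(5F+10q_2)=9F+18q_2 .$$
The expansion also contains contractions of $\tau$ with $\langle h^2\gamma^3\rangle$, and these vanish. Indeed the contracted factor must have type $0$ by \eqref{tau}, and \eqref{spec} excludes this type. Thus $F=q_2$.

Put $\Theta'=\frac12\gamma_{[1]}\cdot\gamma_{[1]}$. This correspondence factors through $\Sym^2T$, where it induces $xy\mapsto xy+\frac12q(x,y)q^{-1}$. So it is killed by the polynomial $x(x-1)(x-12)$. By the shape of $\tau$ we have $\Theta\circ\gamma_{[0]}=\Theta'\circ\gamma_{[0]}$ and $\Theta'\circ\gamma_{[1]}=0$.

We may now take $\pi_0=1-p^2=1-\gamma_{[1]}\circ h^2$, and then $\Theta'\circ\pi_0\circ\varpi=\Theta'$. Hence $u=\pi_0\circ\varpi\circ\Theta'$ is killed by the same polynomial as $\Theta'$. Equation \eqref{eps} reads
$$(u\otimes1+1\otimes u+10)\,\gamma_{[0]}=0 .$$
This operator is invertible, so $\gamma_{[0]}=0$.

We conclude that $p\circ\gamma=\gamma$, $\tau=0$ and $P_m=\frac52\gamma$. On $V=T\oplus\RR h$ we have therefore proved (ii) for $k\leq4$. Contracting $F_4$ gives $L\circ l\circ L=25L$.

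\subsubsection*{Step 5: the motive is generated by $V$}
Let $e'$ be the map of (iii) with $l$ replaced by $m$. Its Gram matrix vanishes for $i+j<4$ and is perfect for $i+j=4$. So $e'$ is the inclusion of an orthogonal summand. The complementary projector $\Pi$ is homologically trivial.

Work modulo the two-sided ideal of sums of products $\alpha\times\beta$. There $\Lambda=L$ and $\Lambda^2=L^2+2L(m_1+m_2)$, and $\Pi$ kills both on either side. So \eqref{C4} shows that $(1-a^2)\Pi$ lies in this ideal, say $\Pi=\sum\alpha_i\times\beta_i$. All the numbers $\int\beta_i\cdot\Pi_*\alpha_j$ vanish, hence $\Pi=\Pi\circ\Pi\circ\Pi=0$.

Thus $e'$ is an isomorphism. The pairing between $e'$ and the map of (iii) is again triangular and perfect, which proves (iii).

\subsubsection*{Step 6: degree five}
The cycle $z=m-\frac1{10}l$ pairs to zero with $A^0$, $A^1$ and $A^2$. By (iii) it lies in $\CH^2(T)$, and we regard it as a linear function on $V$. We regard $f$ as a formal function on $V$, and write $\nabla$ and $\square$ for the gradient and Laplacian of $q=t^2+q|_T$. Equation \eqref{E1} says
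$$\frac9{2t}\,\partial_t(f^2)=q(\nabla f)+2ff_m,\qquad f_m=\tfrac1{10}\square f+\partial_zf .$$
Write $f=\frac18q^2+\phi+\cdots$, with $\phi=F_5/5!$. The polynomial $q$ is monic in $t$, so it is not a zero divisor. The terms of degree seven, divided by $q$, give
$$3\phi=q\Big(\frac9{8t}\partial_t\phi-\frac1{40}\square\phi-\frac18\,qz\Big).$$
Hence $\phi=q\psi$ for a cubic $\psi$. Since $\phi$ is even in $t$ and $\langle h^4\gamma\rangle=0$, the cubic $\psi$ does not involve $t$. Using $\square(q\psi)=58\psi+q\,\square\psi$, we find
$$\tfrac{11}5\,\psi=-q\big(\tfrac1{40}\square\psi+\tfrac18z\big).$$
Comparing degrees in $t$ gives $\psi=0$, and then $z=0$. So $F_5=0$, which completes (ii). Finally
$$c_2(X)=\Delta^*\Lambda=l+2m=\tfrac65\,l,$$
which completes (i). \qed

\section{Further remarks}

Theorem \ref{fiber} passes by specialisation to every projective fourfold of $K3^{[2]}$-type. With the vanishing of the $F_k$, $k\geq6$, obtained in Proposition \ref{Fgood}, it gives a multiplicative Chow--K\"unneth decomposition.

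For $K3$ surfaces the analogue of Theorem \ref{fiber} is the decomposition of the small diagonal by Beauville and Voisin \cite{BV}. Section \ref{S4} applies with $\rho(v)=v^2-\frac1{22}q(v)l$. It recovers the theorem of \cite{PY} on the ample locus without Gromov--Witten theory.

We have not proved the conjecture for any other deformation type. Section \ref{S4} uses that the cohomology is generated by $H^2$, and the proof of Theorem \ref{fiber} uses a symplectic resolution that exists only for $v^2=2$.

\end{document}
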